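# The number of families of curves over a fixed base: a bound of optimal order in each parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a complex projective curve of genus $q$ and $S\subset B$ a set of $s$ points, with $2q-2+s>0$. We prove that there are at most $g^{Cg(2q-2+s)}$ non-isotrivial smooth families of curves of genus $g\ge2$ over $B\setminus S$, where $C$ is an absolute effective constant. Lower bounds show that the exponent has the right order of growth in each of $g$, $q$ and $s$.

## 1. Introduction

Put $U=B\setminus S$ and $\chi=2q-2+s$. Consider non-isotrivial relatively minimal fibrations $X\to B$ of genus $g\ge 2$ that are smooth over $U$, up to isomorphism over $B$. Let $N(g,q,s)$ be the supremum of their number over all pairs $(B,S)$. There are no such fibrations if $\chi\le0$, so we assume $\chi\ge1$.

**Previous results.** Parshin [Pa] and Arakelov [A] proved finiteness for each $(B,S)$. Caporaso [C] proved, ineffectively, that $N(g,q,s)<\infty$. Heier [H1] gave the first effective bound, an iterated exponential.

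The best bound I know of is Heier's later one [H2, Corollary 3.1]. For $q\ge2$ it gives
$$N(g,q,s)\le 48g(2g+2q+s)\binom{(N_1+1)d_1}{N_1}^{(N_1+1)\left(d_1\binom{d_1+1}{2}+d_1+1\right)},$$
with explicit $d_1\asymp g(g+q+s)$ and $N_1\asymp qd_1$. The cases $q\le1$ follow by base change. The logarithm of this bound has order $q^2g^5(g+q+s)^5\log(g+q+s)$.

Recently Kong, Liu and Wang [KLW], aiming at a sharper bound, showed that there are $g^{\Theta(g)}$ types of singular fibres. They noted that a bound $g^{O(gs)}$ would follow if a fibration were determined by these types.

**New results.**

**Theorem 1.** *There is an absolute, effectively computable constant $C$ such that, for all $g\ge2$ and $\chi\ge1$,*
$$N(g,q,s)\le g^{Cg\chi}.$$

**Theorem 2.** *Let $q\ge0$ and $s\ge3$.*

(a) *For $g\ge2$ we have $N(g,q,s)\ge (2g+2)^{\chi}/42$.*

(b) *For $g\ge6$ and $k=\lfloor g/3\rfloor$ we have*
$$N(g,q,s)\ge\frac{(2k)!}{84(g-1)(k+1)(2k+1)}=g^{(2/3-o(1))g}.$$

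For $s\geq3$, these theorems determine the order of $\log N$ when one parameter grows and the other two are fixed.

| Growing parameter | Upper bound from [H2] | True order of $\log N$ |
|---|---|---|
| $g$ | $g^{10}\log g$ | $g\log g$ |
| $q$ | $q^7\log q$ | $q$ |
| $s$ | $s^5\log s$ | $s$ |

When $g$ and $\chi$ grow together, a gap remains between $(g+\chi)\log g$ and $g\chi\log g$. I have not computed a numerical value for $C$.

**Method.** As in the finiteness proofs of Imayoshi–Shiga [IS] and McMullen [Mc], we count monodromy representations. Apart from Dehn twists about short geodesics of the fibres, the monodromy is described by $O(\chi)$ mapping classes from a list of size $g^{O(g)}$.

The main task is to count the twists, uniformly as $U$ degenerates. For a geodesic of length $\ell$, we show that $\pi/\ell$ has bounded Laplacian on the base, and that the twisting is approximately the flux of its gradient. An energy estimate then shows that the integer parts of these fluxes are almost determined by their discrete divergence.

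Lemma 1 builds on Bers's inequality [Be] and is in the spirit of Minsky's estimates for complex lengths [Mi]. The setting of Lemma 2 is that of Tromba [T] and Rupflin–Topping [RT]. Counting thick surfaces by combinatorial types, as in Lemma 4, is familiar from [FKM]. Theorem 2(b) uses a variant of the Kodaira–Parshin construction.

## 2. Conventions and quoted results

The constants $C,c>0$ and those in $O(\cdot)$ are absolute and effective, and may change from line to line. Since $g\geq2$, absolute factors can be absorbed into $g^C$.

Fix a closed oriented surface $\Sigma$ of genus $g$, with Teichmüller space $\mathcal T$ and mapping class group $\mathrm{Mod}$. A *curve* on $\Sigma$ is an isotopy class of unoriented essential simple closed curves. A *multicurve* is a set of distinct disjoint curves. The Teichmüller distance is $d_T=\frac12\log K$.

We write $d^ck=dk\circ J$, where $J$ is the complex structure. On a Riemann surface, $\int_e d^ck$ is the flux of $\nabla k$ across the path $e$ from right to left.

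**(F1) Collars** [Bu, Ch. 4]. For a simple closed geodesic $\alpha$ of length $\ell=\ell_\alpha$, put $u_\alpha=\pi/\ell$. Its annular cover is
$$\{\zeta=x+iy:\ 0<y<u_\alpha\}/\mathbb Z,\qquad\text{with metric }\rho|d\zeta|,\quad \rho=\ell/\sin \ell y .$$
The *collar* $\{1\le y\le u_\alpha-1\}$ embeds in the surface. Call $\alpha$ *short* if $u_\alpha\ge20$. Distinct short geodesics have disjoint collars, so a closed surface of genus $g$ has at most $3g-3$ of them. The same holds for cusps, with $u=\infty$ and $\rho=1/y$. The injectivity radius is comparable to $\rho$ in the collars of short geodesics and cusps, and is at least $c$ elsewhere.

**(F2) Schwarz lemma** [R], [FM, Lemma 12.5]. A holomorphic map $f$ from the unit disc to $\mathcal T$ has $\|f'(0)\|_T\le1$. A $K$-quasiconformal map changes geodesic lengths by a factor at most $K$. Hence $|d\log u_\alpha|\le1$ in a holomorphic family over a complete base of curvature $-1$.

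**(F3) Tangent vectors** [Ah], [T]. A smooth path in $\mathcal T$ is represented by hyperbolic metrics $h_t$ on $\Sigma$ with $\dot h_t=\operatorname{Re}\varphi_t$, where $\varphi_t$ is a holomorphic quadratic differential. If the tangent vector $\xi$ corresponds to $\varphi$, then $J\xi$ corresponds to $-i\varphi$. The Weil–Petersson norm $\|\xi\|_{WP}$ is a fixed multiple of $\|\varphi\|_{L^2}$.

The projection onto harmonic Beltrami differentials has $L^\infty$-norm at most $3$. So $\sup|\varphi|_h\le C\|\xi\|_T$, and $\|\xi\|_{WP}\le C\sqrt g\,\|\xi\|_T$.

**(F4) Weil–Petersson geometry** [W1], [W2], [W3, §4]. The metric is Kähler and negatively curved, and any two points are joined by a unique geodesic. So the squared distance $r^2$ from a point is smooth, with $\operatorname{Hess}r^2(\xi,\xi)\ge2\|\xi\|_{WP}^2$.

In the completion of $\mathcal T$, the stratum where a multicurve $\sigma$ is pinched is convex. It is the metric product of the Teichmüller spaces of the components of $\Sigma\setminus\sigma$. Its distance from $X\in\mathcal T$ is at most $C(\sum_{\alpha\in\sigma}\ell_\alpha(X))^{1/2}$.

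**(F5) Mapping classes** [FM], [Pe]. A mapping class has a canonical reduction system $\sigma$, which is unchanged on taking powers. On each component $Y$ of $\Sigma\setminus\sigma$, viewed as a punctured surface, the first return map is periodic or pseudo-Anosov. In the first case its order is at most $42|\chi(Y)|$, where $\chi(Y)$ is the Euler characteristic. In the second case its dilatation satisfies $\log\lambda\ge(\log2)/(6|\chi(Y)|)$.

**(F6) Rigidity** [IS], [Mc]. Two non-isotrivial smooth families over $U$ with conjugate monodromy representations $\pi_1(U)\to\mathrm{Mod}$ are isomorphic.

A relatively minimal fibration is determined by its restriction to $U$. So it suffices to count conjugacy classes of monodromy representations.

Finally, $\mathbb Z^n$ has at most $(2e(1+R/n))^n$ vectors of $\ell^1$-norm at most $R$. Therefore
$$\#\{x\in\mathbb Z^n:\|x\|_1\le g^C\chi\}\le g^{O(g\chi)}\qquad\text{when } n=O(g\chi).\tag{1}$$

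## 3. Three local estimates

### 3.1. Inverse length is almost harmonic

**Lemma 1.** *Let $f$ be a holomorphic map from the unit disc to $\mathcal T$, let $\alpha$ be a curve, and put $u=u_\alpha\circ f$. Then $|\Delta u(0)|\le C$.*

*Proof.* Let $\mathcal L(z,w)$ be the complex length of $\alpha$ in the quasi-Fuchsian group uniformizing $f(z)$ and the mirror image of $f(\bar w)$. By simultaneous uniformization [Be], it is holomorphic on the bidisc. We take the branch with $\mathcal L(z,\bar z)=\ell_\alpha(f(z))$. Put $F=2\pi/\mathcal L$, so that $F(z,\bar z)=2u(z)$. We claim that
$$0\le \operatorname{Re}F(z,w)-u(z)-u(\bar w)\le C\qquad\text{for }|z|,|w|\le\tfrac12.\tag{2}$$

By (F2), the group is conjugate to the Fuchsian group of $f(0)$ by a $3$-quasiconformal map of the sphere. Put the fixed points of $\alpha$ at $0$ and $\infty$, and pass to logarithmic coordinates in which $\alpha$ is translation by $1$. We obtain a $3$-quasiconformal map $G:\mathbb C\to\mathbb C$ with
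$$G(\zeta+1)=G(\zeta)+1,\qquad G(\zeta+2iu(0))=G(\zeta)+iF .$$
The images of the lines $\operatorname{Im}\zeta\in u(0)\mathbb Z$ correspond to the limit set. They cut the torus $\mathbb C/(\mathbb Z+iF\mathbb Z)$, which has area $\operatorname{Re}F$, into two annuli of moduli $u(z)$ and $u(\bar w)$. Each modulus is at most the area of its annulus. This gives the lower bound in (2).

By quasisymmetry, $|G(\zeta+t)-G(\zeta)|\le C|G(\zeta+1)-G(\zeta)|=C$ for $0\le t\le1$. So each image line lies in a horizontal band of height $O(1)$. The two annuli therefore contain straight cylinders of total height at least $\operatorname{Re}F-O(1)$. This gives the upper bound.

By (2), the holomorphic function $F(z,w)-F(z,0)-F(0,w)+F(0,0)$ has real part $O(1)$ for $|z|,|w|\le\frac12$. Its coefficient of $zw$ is therefore $O(1)$. That coefficient is $2\partial\bar\partial u(0)$. ∎

### 3.2. Twisting is a flux

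Let $\sigma$ be a multicurve of short curves on $X\in\mathcal T$. Define $X^\sigma\in\mathcal T$ by giving each cylinder $\{3\le y\le u_\alpha-3\}$, $\alpha\in\sigma$, the conformal structure of $dx^2+dy^2/(u_\alpha-6)^2$. Each cylinder then has modulus $1$. Let $\tau_\alpha$ be the Dehn twist
$$(x,y)\mapsto\Big(x+\frac{y-3}{u_\alpha-6},\,y\Big).$$
We write $\widehat X=X^\sigma$ when $\sigma$ consists of all short curves of $X$.

*The systole of $\widehat X$ is at least $c/g$.* To see this, use the metric $\rho(3)^2(dx^2+dy^2/(u_\alpha-6)^2)$ on the cylinders, and the hyperbolic metric of $X$ elsewhere. Its area is $O(g)$. An essential loop that avoids the cylinders has length at least $c$, by (F1). An essential loop that meets a cylinder either winds around the collar or crosses one of its end bands, so it too has length at least $c$. All extremal lengths on $\widehat X$ are thus at least $c/g$. Since the collar of a geodesic of length $\ell$ has modulus $\pi/\ell-2$, the claim follows.

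**Lemma 2.** *Let $X_t$, $0\le t\le1$, be a smooth path in $\mathcal T$, represented as in* (F3). *Let $\sigma$ be a multicurve whose components are short throughout. Let $\nu(t)$ be the supremum of $|\varphi_t|_{h_t}$ outside the cylinders $\{5<y<u_\alpha-5\}$, $\alpha\in\sigma$, and put $L=\int_0^1\nu\,dt$. Suppose that the integers $n_\alpha$ satisfy*
$$\Big|n_\alpha-\int d^cu_\alpha\Big|\le D,$$
*the integral being along the path. Then $\prod_{\alpha\in\sigma}\tau_\alpha^{-n_\alpha}$ is represented by a $K$-quasiconformal map $X_0^\sigma\to X_1^\sigma$ with $K\le e^{CL}(1+D)^2$.*

*Proof.* Fix $\alpha\in\sigma$ and choose collar coordinates $x_t+iy_t$ smoothly in $t$. Write $\varphi_t=\varphi(\zeta)d\zeta^2$, and let $\langle\cdot\rangle$ denote the mean over $x$. The number $\varphi_0=\langle\varphi\rangle$ is independent of $y$. On $2\le y\le4$, both $\varphi$ and $\varphi'$ are $O(\nu)$, by Cauchy's estimate.

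The first variation of length gives $\dot\ell=\operatorname{Re}\varphi_0/(2\ell)$. For the velocity $\xi$ of the path we therefore have
$$d(\ell_\alpha^2)(\xi)=\operatorname{Re}\varphi_0,\qquad d^cu_\alpha(\xi)=-\frac{\pi}{2\ell^3}\operatorname{Im}\varphi_0.\tag{3}$$

Put $a=\dot x_t$ and $b=\dot y_t$, the derivatives being taken at a fixed point of $\Sigma$. Put also
$$\kappa=\partial_y\log\rho=-\ell\cot\ell y,\qquad \varepsilon=\dot\ell\,\partial_\ell\log\rho=\dot\ell\,(1-\ell y\cot\ell y)/\ell.$$
Differentiating $h_t=\rho^2(dx_t^2+dy_t^2)$ gives
$$a_x+\kappa b+\varepsilon=\frac{\operatorname{Re}\varphi}{2\rho^2},\qquad b_y+\kappa b+\varepsilon=-\frac{\operatorname{Re}\varphi}{2\rho^2},\qquad a_y+b_x=-\frac{\operatorname{Im}\varphi}{\rho^2}.\tag{4}$$
Averaging the third equation gives $\langle a\rangle'=-\rho^{-2}\operatorname{Im}\varphi_0$. Since $\int_0^{u_\alpha}\rho^{-2}dy=\pi/(2\ell^3)$, formula (3) yields
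$$\langle a\rangle(u_\alpha-3)-\langle a\rangle(3)=d^cu_\alpha(\xi)+O(\nu).\tag{5}$$

Now restrict to $2\le y\le4$. There $|\kappa|\asymp1$, and $\varepsilon$ and $\varepsilon_y$ are $O(\ell|\dot\ell|)=O(\nu)$. Subtract the $x$-derivative of the third equation in (4) from the $y$-derivative of the first, and eliminate $b_y$ using the second. Since $\kappa'-\kappa^2=\ell^2$, we get
$$\ell^2b-b_{xx}=O(\nu).$$
Fourier expansion in $x$ gives $b-\langle b\rangle=O(\nu)$. Averaging the first equation gives $\langle b\rangle=O(\nu)$. Hence $b$ and $a_x$ are $O(\nu)$, and so the vector field
$$V=(a-\langle a\rangle(3))\,\partial_x+b\,\partial_y$$
is $O(\nu)$. Its Lie derivative $\mathrm{Lie}_Vh_t=\dot h_t-2\varepsilon h_t$ is also $O(\nu)$.

Multiply $-V$ by a fixed cutoff function of $y$ that is supported in $(2,4)$ and equals $1$ near $3$. Do the same at the other end of the collar, in the coordinates $(-x,u_\alpha-y)$, and for every $\alpha\in\sigma$. The sum is a vector field $Z_t$ on $\Sigma$ with $\mathrm{Lie}_{Z_t}h_t=O(\nu)$.

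Let $\Phi_t$ be its flow. It carries the circle $y_0=3$ to the circle $y_t=3$, rotating it at the rate $\langle a\rangle(3)$. The same holds at the other end, with the rate $\langle a\rangle(u_\alpha-3)$. So $\Phi_t$ carries the cylinders $\{3\le y\le u_\alpha-3\}$ of $h_0$ to those of $h_t$. Outside them, the identity
$$\tfrac d{dt}\Phi_t^*h_t=\Phi_t^*(\dot h_t+\mathrm{Lie}_{Z_t}h_t)$$
shows that $\Phi_1$ is $e^{CL}$-bilipschitz.

By (5), on the cylinder of $\alpha$ the map $\Phi_1$ is homotopic, relative to the boundary, to an affine map with total shear $\int d^cu_\alpha+O(L)$. Replace it by the affine map with the same boundary values whose shear is smaller by $n_\alpha$. Between cylinders of modulus $1$, this has dilatation at most $(1+D+CL)^2$. The resulting map of $\Sigma$ represents $\prod\tau_\alpha^{-n_\alpha}$. ∎

The number $|\varphi_0|$ is at most $C$ times the $L^2$-norm of $\varphi$ on $1\le y\le2$. So (3) also gives
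$$|d(\ell_\alpha^2)(\xi)|\le C\|\xi\|_{WP}\qquad\text{wherever $\alpha$ is short.}\tag{6}$$

### 3.3. Long annuli in the base

**Lemma 3.** *Let $0<M\le\infty$. Let $f:\{0<\operatorname{Im}z<M\}\to\mathcal T$ be holomorphic, with $f(z+1)=\mu f(z)$ for some $\mu\in\mathrm{Mod}$. If $R=\min(\operatorname{Im}z,M-\operatorname{Im}z)\ge Cg^2$, then*
$$\|f'(z)\|_{WP}\le g^CR^{-7/6}.$$

*Proof.* Put $X=f(z)$. By (F2), $d_T(X,\mu^kX)\le |k|/R$. Let $\sigma$ be the canonical reduction system of $\mu$.

*Step 1: there are no pseudo-Anosov pieces.* Let $Y$ be a component of $\Sigma\setminus\sigma$ with period $p$, so that $p|\chi(Y)|\le2g-2$. Suppose that $\mu^p$ is pseudo-Anosov on $Y$. Then lengths of curves in $Y$ grow at the rate $\lambda$ under iteration, so $\log\lambda\le2p/R$. This contradicts (F5).

Hence, by (F5), there is $k_Y\le84g$ such that $\mu^{k_Y}$ is trivial on every component in the orbit of $Y$.

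*Step 2: the curves of $\sigma$ are very short.* Let $\alpha\in\sigma$ have the components $Y$ and $Y'$ on its two sides, and put $k=k_Yk_{Y'}$. Then $\mu^k$ has a representative that is the identity on $Y$ and $Y'$ and is an $n$-fold twist on an annulus around $\alpha$. Here $n\ne0$, because some power of $\mu$ is a multitwist with canonical reduction system $\sigma$.

Put $j=\lfloor R/k\rfloor$. The class $\mu^{kj}$ is represented by an $e^2$-quasiconformal self-map of $X$. Lift it to the strip $0<y<u_\alpha$ so that it commutes with translation by $1$. Its boundary values depend only on the homotopy class. So a suitable lift fixes the limit points of the lift of $Y$ on one boundary line, and translates those of the lift of $Y'$ on the other line by $\pm nj$.

The boundary maps are monotone. Hence every vertical crossing segment has an image of Euclidean length at least $j-2$. The length–area inequality gives $(j-2)^2\le e^2u_\alpha^2$. Therefore $\ell_\alpha(X)\le Cg^2/R$.

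*Step 3: the horizontal line through $z$ has small image.* By (F4), the stratum of $\sigma$ contains a point $P$ with $d_{WP}(X,P)\le g^CR^{-1/2}$. If $\sigma$ is empty, take $P=X$. By (F3) and the triangle inequality, $d_{WP}(P,\mu P)\le g^CR^{-1/2}$.

Group the factors of the stratum into $\mu$-orbits. On each group, $\mu$ acts as an isometry of order at most $84g$. Thus $d_{WP}(P,\mu^kP)\le84g\,d_{WP}(P,\mu P)$ for every integer $k$. Consequently the function $r(\zeta)=d_{WP}(X,f(z+\zeta))$ satisfies $r\le g^CR^{-1/2}$ for all real $\zeta$.

*Step 4: the derivative.* A holomorphic map into a Kähler manifold is conformal and harmonic. So (F4) gives $\Delta r^2\ge4\|f'\|_{WP}^2\ge4|\nabla r|^2$, which means that $\log r$ is subharmonic.

On $|\zeta|\le R/2$ we have $r\le C\sqrt g$. In each half of this disc, the real diameter has harmonic measure greater than $1/3$ at points with $|\zeta|\le R/4$. Hence $r\le g^CR^{-1/6}$ on $|\zeta|\le R/4$. The lemma follows from the maximum principle for $\log r-\log|\zeta|$. ∎

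## 4. Counting in the thick part

**Lemma 4.** *For each $a\ge1$ there is an effective constant $C_a$, independent of $g$, with the following property. There is a set $\mathcal D\subset\mathcal T$, containing a $\mathrm{Mod}$-translate of every point of systole at least $g^{-a}$, such that:*

(i) *at most $g^{C_ag}$ multicurves have length at most $g^a$ at some point of $\mathcal D$;*

(ii) *at most $g^{C_ag}$ classes $\psi\in\mathrm{Mod}$ satisfy $d_T(\psi Y,Y')\le a\log g$ for some $Y,Y'\in\mathcal D$.*

*Proof.* In this proof, constants may depend on $a$. A *frame* is an ordered pair $(P,Q)$ of multicurves that together fill $\Sigma$ and have $i(P,Q)\le6g$. In minimal position, a frame is a ribbon graph with at most $12g$ edges. So there are $g^{O(g)}$ orbits of frames. Fix one *standard* frame in each orbit. The stabilizer of a frame is finite, and hence has order at most $84(g-1)$ [FM].

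Coning off the complementary discs of a frame gives a triangulation with $O(g)$ edges. A multicurve $\gamma$ with $i(\gamma,P)+i(\gamma,Q)\le I$ can be drawn with all normal coordinates at most $I$. So there are at most $(I+1)^{O(g)}$ such multicurves.

Let $X$ have systole at least $g^{-a}$. It has a pants decomposition $P$ whose curves have length $O(g)$ [Bu, Ch. 5]. By the formula for right-angled hexagons, the three seams of each pair of pants have length $O(g)$. Along each curve of $P$, join the two seam endpoints on one side to the two on the other side, by disjoint arcs in a thin annulus. This produces a multicurve $Q$ of length $O(g^2)$ that meets $P$ in $6g-6$ points. All complementary regions are hexagons, so $(P,Q)$ is a frame.

Let $\mathcal D$ be the set of points of systole at least $g^{-a}$ on which some standard frame has length $O(g^2)$, with the constant just obtained.

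Two geodesic segments shorter than half the systole cross at most once. So $i(\gamma,\gamma')\le g^C\ell(\gamma)\ell(\gamma')$ at every point of $\mathcal D$. This proves (i), and it also proves (i) with any fixed power of $g$ as the length bound.

In (ii), $\psi$ sends a standard frame to a pair of multicurves of length at most $g^C$ on $Y'$, by (F2). There are $g^{O(g)}$ choices for the frame and its image, and they determine $\psi$ up to $84(g-1)$ possibilities. ∎

## 5. The surface of short curves

### 5.1. Cells in the base

Give $U$ its hyperbolic metric, which has area $2\pi\chi$. It has $O(\chi)$ short geodesics and cusps. For these we write $M$ in place of $u$, so that $M=\infty$ at a cusp.

By Lemma 3 and (6), we can fix $H=g^{a_1}\ge 20$, with $a_1$ absolute, so that the following holds.

> **(N)** Let $f$ be as in Lemma 3. Take a path in $\{H\le y\le M-H\}$ made of a vertical segment and a horizontal segment of Euclidean length at most $3g$. Its image has Weil–Petersson length at most $1$. Moreover, a curve with $u_\alpha\ge40$ at the start of the path stays short along it.

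For each collar of $U$ with $M\ge3H$, call $\{H\le y\le M-H\}$ a *neck*. Let $U_0$ be the closure of the complement of the necks.

Remove the parts $\{3<y<M-3\}$ of the collars of all short geodesics and cusps. What remains has uniformly bounded geometry and area $O(\chi)$. So it has a triangulation by $O(\chi)$ triangles with smooth sides, each uniformly bilipschitz to a unit equilateral triangle. The rest of $U_0$ consists of annuli, which we cut along $x=0$, adding the endpoints of the cuts as vertices.

This divides $U_0$ into $O(\chi)$ discs, called *faces*. Each face has $O(1)$ edges, area $O(1)$, and intrinsic diameter and perimeter $O(\log g)$. We call these edges *ordinary*. In each compact neck we add the segment $x=0$ as a further edge, called a *bridge*.

The resulting graph $\Gamma$ has $O(\chi)$ edges, which we orient. Its complementary regions are discs and punctured discs, so $\pi_1(\Gamma)\to\pi_1(U)$ is surjective. None of these choices depends on a family.

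### 5.2. The pattern of a family

Given a smooth family over $U$, let $\mathcal C\to U$ be the covering space whose fibre over $b$ is the set of curves on $X_b$. Give it the metric pulled back from $U$. The function $u(b,\alpha)=u_\alpha(X_b)$ satisfies
$$|d\log u|\le1,\qquad|\Delta u|\le C,$$
by (F2) and Lemma 1.

Fix $T=g^{a_2}$, with $a_2$ absolute, such that $T\ge40e^{\operatorname{diam}F}$ for every face $F$.

- A lift of a closed face to $\mathcal C$ is *active* if $u\ge T$ somewhere on it. Then $u\ge40$ on all of it.
- A component of the preimage of a neck is *active* if $u\ge40$ somewhere on it.

Consider an active component over a neck. In the notation of Lemma 3, we have $u_\alpha(f(z_0))\ge40$ for some $\alpha$ and $z_0$. By (N), $\alpha$ is short on the whole box $|x-x_0|\le3g$, $H\le y\le M-H$. So the curves $\mu^{-k}\alpha$ with $0\le k\le3g$ are short on $f(z_0)$, and $\alpha$ has a period $p\le3g-3$.

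The component is therefore an annulus with coordinates $x\in\mathbb R/p\mathbb Z$ and $H\le y\le M-H$. The box covers it, so $u\ge20$ on all of it. Its area is $O(g)$. We call it an *active annulus*.

Let $W\subset\mathcal C$ be the interior of the union of the active faces and annuli. It contains $\{u\ge T\}$. An *edge of $W$* is either a lift of an ordinary edge with active cells on both sides, or a lift of a bridge lying in an active annulus.

All active cells consist of short curves, so there are at most $3g-3$ active sheets over each face or neck. Thus $W$ has $O(g\chi)$ faces, annuli and edges.

Cut all necks along $x=0$, and number the active sheets over each face and each cut neck. Record the number of sheets, and record which numbered sheets are adjacent across each ordinary edge and each cut. We call this record the *pattern* of the family. It consists of $O(\chi)$ partial matchings between sets of size at most $3g$. Hence
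$$\text{there are at most } g^{O(g\chi)}\text{ patterns.}\tag{7}$$
The pattern determines the surface $W\to U$ together with its numbered cells.

Finally, fix a smooth function $\eta:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,3]$ and $1$ on $[4,\infty)$. Put $v=u\,\eta(u/T)$. Then
$$v\ge0,\qquad |dv|\le Cu,\qquad|\Delta v|\le g^C,\qquad|d(u-v)|\le g^C.\tag{8}$$
Since $3>e$, the unit neighbourhood of the support of $v$ lies in $W$. We regard $v$ as a function on $W$, extended by zero wherever necessary.

## 6. Counting the fluxes

**Proposition 5.** *Among the families with a given pattern, the integer vector*
$$n=\Big(\Big\lfloor\int_ed^cv\Big\rfloor\Big)_{e\text{ an edge of }W}$$
*takes at most $g^{O(g\chi)}$ values.*

*Proof.* All the functions $v$ in question live on the same surface $W$. Let $W_0$ be its part over $U_0$.

**Step 1: a network.** Form a directed graph whose nodes are the active faces and the boundary circles of the active annuli. It has two kinds of arcs, and each arc carries a flux $\theta$.

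- Each ordinary edge $e$ of $W$ gives an arc from the node on its right to the node on its left. Put $\theta(e)=\int_ed^cv$.
- Each compact active annulus $A$ gives an arc from its lower circle to its upper circle. With $m(y)=\int_0^pv(x,y)\,dx$, put
$$\theta(A)=\frac{m(M-H)-m(H)}{M-2H}.$$

Let $\operatorname{div}$ denote outflow minus inflow. We claim that $\operatorname{div}\theta\le g^C$ at every node.

At a face $F$, the divergence is $\int_F\Delta v$. On an annulus, the flux through the circle at height $y$ is $m'(y)$, and it varies by at most $\int_A|\Delta v|\le g^C$. For compact $A$, the number $\theta(A)$ is the average of $m'$, so the claim holds at both circles. Over a cusp, $m\ge0$ forces $m'(H)\ge-g^C$, and the divergence at the circle is $-m'(H)$. This proves the claim.

The divergences sum to zero, so $\|\operatorname{div}\theta\|_1\le g^C\chi$. The same bound then holds for $\operatorname{div}\lfloor\theta\rfloor$. By (1), this integer vector takes at most $g^{O(g\chi)}$ values.

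Now take two families with the same $\operatorname{div}\lfloor\theta\rfloor$, and mark their data by the subscripts $1$ and $2$. By (1), it suffices to prove
$$\|n_1-n_2\|_1\le g^C\chi.\tag{9}$$

**Step 2: the long annuli contribute with a favourable sign.** Put
$$w=v_1-v_2,\qquad t=\theta_1-\theta_2,\qquad z=\lfloor\theta_1\rfloor-\lfloor\theta_2\rfloor.$$
Then $\operatorname{div}z=0$. On every arc we have $|t-z|<1$ and $tz\ge0$. Put
$$G_F=\max_F|dw|,\qquad G=\sum_FG_F,$$
where the sum is over the active faces.

Assign to a face $F$ the value $w_F$ of $w$ at one of its points. Assign to a circle $\gamma$ the mean $w_\gamma$ of $w$ on it. For an arc, let $\delta w$ be the value at its head minus the value at its tail. Faces have diameter $O(\log g)$ and circles have $O(g)$ edges, so
$$\sum_e|\delta w(e)|\le g^CG.$$
Here and in Step 3, $e$ runs over the ordinary edges of $W$.

Since $\operatorname{div}z=0$, the sum of $z\,\delta w$ over all arcs is zero. On the arc of an annulus $A$, the number $\delta w(A)$ is a positive multiple of $t(A)$, so $z(A)\delta w(A)\ge0$. Hence $\sum_ez(e)\delta w(e)\le0$, and
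$$\sum_et(e)\,\delta w(e)\le\sum_e\big(t(e)-z(e)\big)\,\delta w(e)\le g^CG.\tag{10}$$
This bound does not depend on the lengths of the necks.

**Step 3: an energy estimate.** On each active annulus put $w^\perp=w-\langle w\rangle$, where $\langle w\rangle$ is the mean over $x$.

Over a cusp, $|d\log u|\le1$ implies that $u/y$ is bounded. By (8), $\partial_xw$ is bounded there, and hence so is $w^\perp$. The quantity
$$\sum_{A\text{ over cusps}}\int_0^pw^\perp\,\partial_yw^\perp\,dx$$
is thus the derivative of a bounded function of $y$. Choose a height $y\ge H+1$ at which it is at most $1$, and truncate all annuli over cusps at that height. Put
$$E=\int_{W_0}|dw|^2+\sum_A\int_A|dw^\perp|^2 .$$

Apply Green's formula on $W_0$ and on each $A$. The boundary terms involving $w^\perp$ cancel along the circles, and we obtain
$$E\le-\int_{W_0}w\,\Delta w+\sum_\gamma w_\gamma t_\gamma-\sum_A\int_Aw^\perp\Delta w+1 ,$$
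where $t_\gamma$ is the flux of $\nabla w$ out of $W_0$ through $\gamma$.

In the first integral, replace the factor $w$ by $w_F$ on each face $F$. By (8), the error is at most $g^CG$. The first two terms then become exactly $\sum_et(e)\delta w(e)$, which is bounded by (10).

For the third term, note that $\int_A\rho^4\,dx\,dy=O(g)$. The Cauchy–Schwarz inequality and Wirtinger's inequality in $x$ give
$$\int_A|w^\perp\Delta w|\le g^C\Big(\int_A|w^\perp|^2dx\,dy\Big)^{1/2}\le g^C\Big(\int_A|dw^\perp|^2\Big)^{1/2}.$$
Summing over the $O(g\chi)$ annuli, we conclude that
$$E\le g^C\big(G+\sqrt{\chi E}\big)+1.\tag{11}$$

**Step 4: gradients are controlled by energy.** Take $r=c/H$. Balls of radius $2r$ centred in $U_0$ are embedded, meet $O(1)$ faces, and enter a neck to Euclidean depth at most $1$.

If $G_F>0$, it is attained at a point of the support of $w$. The ball $B_F$ of radius $r$ about that point lies in $W$. The interior gradient estimate for Poisson's equation gives
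$$G_F^2\le Cr^{-2}\int_{B_F}|dw|^2+Cr^2\sup|\Delta w|^2.$$
The balls $B_F$ overlap with multiplicity $O(g)$.

It remains to bound the energy of $w$ on the band $S^+$ of Euclidean height $1$ just inside an annulus, along a boundary circle. Let $S^-$ be the band of height $1$ on the other side of that circle, with $w=0$ on inactive faces. Now put $m(y)=\int_0^pw\,dx$. On either band,
$$\int|dw|^2=\int|dw^\perp|^2+\frac1p\int m'(y)^2dy .$$
Across the two bands, $m'$ varies by at most $g^C$. Therefore
$$\int_{S^+}|dw|^2\le\int_{S^+}|dw^\perp|^2+2\int_{S^-}|dw|^2+g^C.$$
Summing gives $\sum_FG_F^2\le g^C(E+\chi)$, and hence
$$G\le g^C\sqrt{\chi(E+\chi)}.\tag{12}$$
Together, (11) and (12) give $E\le g^C\chi$ and $G\le g^C\chi$.

**Step 5: conclusion.** The sum of $|\int_ed^cw|$ over the ordinary edges is at most $g^CG$.

For a bridge $e$ in a compact active annulus $A$, every smooth function $k$ on $A$ satisfies
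$$\Big|\int_ed^ck\Big|\le\int_A|\Delta k|+\int_{\partial A}|dk|.\tag{13}$$
Indeed, the left side is a value of $|I|$, where $I(x)=\int_H^{M-H}k_x\,dy$. The function $I$ has mean zero, so $|I|\le\int_0^p|I'|\,dx$. Inequality (13) now follows from
$$I'(x)=\int_H^{M-H}(k_{xx}+k_{yy})\,dy-\big[k_y\big]_H^{M-H}.$$

Apply (13) to $w$. The sum over all bridges of $W$ is at most $g^C(\chi+G)$. This proves (9). ∎

## 7. Proof of Theorem 1

By (7) and Proposition 5, we may fix the pattern and the vector $n$, at the cost of a factor $g^{O(g\chi)}$.

Let $e$ be an edge of $\Gamma$ from $b$ to $b'$. Let $P_e:X_b\to X_{b'}$ be the isotopy class given by transport along $e$. The edges of $W$ over $e$ define a numbered multicurve $\sigma_e$ on $X_b$, whose components stay short along $e$. For $\alpha\in\sigma_e$, let $n_{e,\alpha}$ be the corresponding entry of $n$.

We apply Lemma 2 along $e$, with the multicurve $\sigma_e$. First,
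$$\Big|n_{e,\alpha}-\int_e d^cu_\alpha\Big|\le g^C .$$
For an ordinary edge this follows from (8). For a bridge it follows from (8) and (13) with $k=u-v$.

Next, $L=O(\log g)$. For an ordinary edge this follows from (F2) and (F3), since the edge has length $O(\log g)$. Along a bridge, every curve outside $\sigma_e$ has $u<40$. So the injectivity radius is at least $c$ on the region that defines $\nu$. The mean value inequality gives $\nu\le C\|\xi\|_{WP}$, and then $L\le C$ by (N).

Finally, every curve outside $\sigma_e$ has $u<T$ at both ends of $e$. So the identity maps $X_b^{\sigma_e}\to\widehat X_b$ and $X_{b'}^{\sigma_e}\to\widehat X_{b'}$ are $T$-quasiconformal. By Lemma 2, the class
$$P_e\circ\prod_{\alpha\in\sigma_e}\tau_\alpha^{-n_{e,\alpha}}$$
therefore contains a $g^C$-quasiconformal map $\widehat X_b\to\widehat X_{b'}$.

Each $\widehat X_b$ has systole at least $c/g$. Each $\alpha\in\sigma_e$ has length at most $\pi$ on $\widehat X_b$, because it is the core of an annulus of modulus $1$. Apply Lemma 4 with a sufficiently large absolute $a$. At each vertex $b$, choose a marking $m_b:\Sigma\to X_b$ that puts $\widehat X_b$ in $\mathcal D$. Then
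$$m_{b'}^{-1}P_e\,m_b=\psi_e\prod_{\alpha\in\sigma_e}\tau_{m_b^{-1}\alpha}^{\,n_{e,\alpha}},$$
where $\psi_e$ belongs to the list in Lemma 4(ii) and $m_b^{-1}\sigma_e$ belongs to the list in Lemma 4(i). A multicurve has at most $(3g)!$ numberings. So the left side has $g^{O(g)}$ possible values.

There are $O(\chi)$ edges. Since $\pi_1(\Gamma)\to\pi_1(U)$ is surjective, the classes $m_{b'}^{-1}P_em_b$ determine the monodromy up to conjugacy. Hence at most $g^{O(g\chi)}$ conjugacy classes of monodromy occur. Theorem 1 follows from (F6). ∎

## 8. Proof of Theorem 2

Let $B$ be the smooth projective model of $w^{2q+1}=t(t-1)$. The map $t:B\to\mathbb P^1$ is totally ramified over $0,1,\infty$, and $B$ has genus $q$. Let $S$ be any set of $s$ points containing the three ramification points. Then $t$ is a nonconstant map $U\to\mathbb P^1\setminus\{0,1,\infty\}$.

The automorphism group of a smooth genus $g$ family over a connected base injects into that of any fibre. So it has order at most $84(g-1)$.

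**(a)** The equation
$$y^2=(x^{g+1}-1)(x^{g+1}-t)$$
defines a smooth family of genus $g$ over $U$. It is non-isotrivial, because the cross-ratios of its branch points vary. The group $\Lambda=\mathbb Z/(g+1)\times\mathbb Z/2$ acts faithfully on it, multiplying $x$ and $y$ by roots of unity.

Since $\pi_1(U)$ is free of rank $\chi+1$, there are $(2g+2)^{\chi+1}$ homomorphisms $\epsilon:\pi_1(U)\to\Lambda$. Each gives a twist $X_\epsilon$. It is the quotient of the pullback $\widetilde X$ to the universal cover of $U$, with $\gamma\in\pi_1(U)$ acting by $\epsilon(\gamma)\gamma$.

An isomorphism $X_\epsilon\cong X_{\epsilon'}$ over $U$ lifts to an automorphism of the family $\widetilde X$ that conjugates the first action into the second. This automorphism and $\epsilon$ determine $\epsilon'$. So each isomorphism class contains at most $84(g-1)$ twists, which proves (a).

**(b)** Write $g=3k+j$ with $k\ge2$ and $j\in\{0,1,2\}$. A $(2k+1)$-cycle is a product of two $(2k+1)$-cycles in exactly $(2k)!/(k+1)$ ways [Bo]. Dividing by the order of its centralizer, we get at least
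$$\frac{(2k)!}{(k+1)(2k+1)}$$
non-isomorphic bipartite ribbon graphs with two vertices, $2k+1$ edges and one face. They have genus $k$. Attach $2j$ leaves to each of them. They remain non-isomorphic, since deleting the leaves recovers the original graph.

By Riemann's existence theorem, we obtain as many non-isomorphic pairs $(D,\beta)$. Here $D$ is a projective curve of genus $k$, and $\beta:D\to\mathbb P^1$ is branched only over $0,1,\infty$. The map $\beta$ has odd degree $d=2k+1+2j$ and a single pole $P$.

Let $X\to D\times U$ be the normalized double cover $y^2=\beta-t$. Its branch divisor is the disjoint union of $\{\beta=t\}$ and $\{P\}\times U$, and is étale of degree $d+1$ over $U$. So $X\to U$ is smooth. By the Hurwitz formula, its fibres have genus $3k+j=g$.

If all fibres were isomorphic, only finitely many branch sets in $D$ could occur, because a fibre has finitely many involutions and $\operatorname{Aut}D$ is finite. The branch sets vary with $t$, so the family is non-isotrivial.

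The family together with its involution determines $(D,\beta)$. Indeed, an isomorphism $D\times U\cong D'\times U$ over $U$ comes from a fixed isomorphism $D\cong D'$, since $k\ge2$. If it respects the branch divisors, it carries $\beta^{-1}(t)$ to $\beta'^{-1}(t)$ for infinitely many $t$, and hence carries $\beta$ to $\beta'$.

Each family has at most $84(g-1)$ involutions, which proves (b). ∎
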